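\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{openquestion}[theorem]{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\TV}{\operatorname{TV}}

\title[Non-uniqueness for small Riemann data]{Non-uniqueness of piecewise smooth entropy solutions for small Riemann data: the Strong Trace Property is not sufficient}
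\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider strictly hyperbolic systems of conservation laws in one space dimension with a strictly convex entropy. We construct a smooth system of $26$ equations for which Riemann problems with arbitrarily small data have a continuum of piecewise smooth solutions. These solutions are small in $L^\infty$ and their total variation is bounded uniformly in time. Their only discontinuities are finitely many non-interacting Lax shocks, which dissipate every convex entropy. In the same system, arbitrarily weak centered rarefaction waves fail to be unique among entropy solutions of bounded variation. Thus weak-BV uniqueness does not extend to general systems, the Strong Trace Property does not imply uniqueness even for small solutions, and the a priori smallness of the total variation cannot be removed from the $L^1$ uniqueness theory. For any prescribed size of the data, the system can be taken genuinely nonlinear in all families. The proof does not use convex integration. Instead, resonant interactions trap high-frequency waves inside a rarefaction fan, which amplifies them.
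\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Riemann problem for a system of $n$ conservation laws,
\begin{equation}\label{eq:system}
U_t+F(U)_x=0,\qquad
U(x,0)=\begin{cases}U_L,&x<0,\\ U_R,&x>0.\end{cases}
\end{equation}
The unknown takes values in an open ball $\cV\subset\R^n$, and $F$ is $C^\infty$ on $\overline\cV$. All our systems are \emph{strictly hyperbolic}: $DF(U)$ has $n$ distinct real eigenvalues at every state. A characteristic family is \emph{genuinely nonlinear} on a set if the derivative of its eigenvalue along its eigenvector vanishes nowhere on that set.

A $C^2$ function $\eta$ is an \emph{entropy}, with flux $q$, if $\nabla q=DF^{\mathsf T}\nabla\eta$. We call it strictly convex if $D^2\eta>0$ on $\overline\cV$. The corresponding entropy inequality is
\begin{equation}\label{eq:entropy}
\eta(U)_t+q(U)_x\le0
\end{equation}
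in the sense of distributions. When $U_L$ and $U_R$ are close, \eqref{eq:system} has a classical self-similar solution, found by Lax \cite{Lax} (see \cite{BB} for general fluxes). We ask whether it is the only admissible solution.

\subsection{$L^1$ and $L^2$ theories}
For data of small total variation, global solutions exist \cite{Glimm} and form an $L^1$-Lipschitz semigroup \cite{BLY}. Bianchini and Bressan \cite{BB} proved this for every smooth strictly hyperbolic system, without genuine nonlinearity. The strongest uniqueness theorems in this setting are those of Bressan and Guerra \cite{BG} and of Bressan and De Lellis \cite{BDL}. By the latter, a weak solution whose shocks satisfy the Liu condition is a semigroup trajectory, \emph{provided that it stays in the domain of the semigroup}. So the total variation of the competing solution is assumed to be small at all times. Among self-similar solutions smallness in $L^\infty$ is enough, under the structural assumptions of Elling and Roberts \cite{ER}.

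The $L^2$ theory, which goes back to DiPerna \cite{DiPerna}, aims to remove the smallness assumption on the competitor. Chen, Krupa and Vasseur \cite{CKV} proved, for a class of $2\times2$ systems, that small BV solutions are unique among bounded entropy solutions with strong traces. This is called \emph{weak-BV uniqueness}. Chen, Faile and Krupa \cite{CFK} treat the full Euler system, as a step towards general $n\times n$ systems. The known difficulty lies in the intermediate families, where the weighted contraction behind the method can fail (Kang and Vasseur \cite{KV}; see also Faile \cite{Faile}). Failure of contraction does not by itself decide whether uniqueness fails.

\subsection{Strong Trace Property}
Following Leger and Vasseur \cite{LV}, a bounded function $U$ has the \emph{Strong Trace Property} if along each Lipschitz curve $x=h(t)$ there are bounded functions $U_\pm(t)$ with
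\[
\lim_{\rho\to0}\int_0^T\sup_{0<y<\rho}|U(h(t)\pm y,t)-U_\pm(t)|\,dt=0\qquad\text{for all }T>0 .
\]
Krupa \cite{Krupa} recently showed that this hypothesis cannot be dropped. For a $p$-system with non-convex pressure, he found large Riemann data whose solution is unique among solutions with strong traces, but not among bounded entropy solutions. He asked whether the Strong Trace Property is the exact boundary between uniqueness and non-uniqueness. He also asked whether, within one regularity class, some data can have unique solutions while others do not. Compare Open Problem~6 in Bressan's survey \cite{Bressan}.

Two other examples are close to our subject. Sever \cite{Sever} found a genuinely nonlinear $5\times5$ system with a convex entropy for which uniqueness of self-similar solutions fails in the large. Chen, Vasseur and Yu \cite{CVY} constructed non-unique continuous weak solutions by convex integration, without an entropy inequality. To our knowledge, no earlier example has both small data and solutions of bounded variation.

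\subsection{Main theorem}
We work in a much smaller class than that of the $L^2$ theory.

\begin{definition}\label{def:adm}
An \emph{admissible BV solution} of \eqref{eq:system} is a weak solution $U\in C([0,\infty);L^1_{\rm loc})$, with values in $\cV$, such that
\begin{itemize}
\item $\sup_{t>0}\TV(U(\cdot,t))<\infty$;
\item \eqref{eq:entropy} holds for every convex entropy of the system;
\item every jump of $U$ satisfies the Lax inequalities and the Liu condition.
\end{itemize}
\end{definition}

\begin{theorem}[Main theorem -- non-uniqueness in BV for small Riemann data]\label{thm:main}
Let $n=26$. There are a ball $\cV\subset\R^n$ centered at $0$ and a strictly hyperbolic system $(F^*,\eta^*,q^*)$ on $\overline\cV$, with $\eta^*$ strictly convex, for which the following holds. For every $\delta>0$ and $k\in\mathbb N$ there is a smooth system $(F,\eta,q)$, within distance $\delta$ of $(F^*,\eta^*,q^*)$ in $C^k(\overline\cV)$, which is strictly hyperbolic, has the strictly convex entropy $\eta$, is genuinely nonlinear on $\overline\cV$ in every family, and has both of the following properties.
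\begin{enumerate}
\item[(a)] There are states $U_L,U_R$, joined by a single centered rarefaction wave, for which \eqref{eq:system} has a continuum of distinct admissible BV solutions with $|U|<\delta$.
\item[(b)] There are states $U_L,U_R$ for which \eqref{eq:system} has a continuum of distinct admissible BV solutions with $|U|<\delta$ that are piecewise smooth for $t>0$. Each is $C^\infty$, up to the boundary, in the regions cut out by $26$ disjoint smooth curves issuing from the origin. It is continuous across two of these curves, and the other $24$ are Lax shocks.
\end{enumerate}
\end{theorem}

These systems have uniformly bounded derivatives, uniformly separated speeds and uniformly convex entropies. They can be combined into one system.

\begin{theorem}[One system, arbitrarily small data]\label{thm:one}
There is a smooth strictly hyperbolic system on $\overline\cV$, with a strictly convex entropy, for which \textup{(a)} and \textup{(b)} hold for every $\delta>0$. For each $\delta$, the solutions take values in a ball on which every family is genuinely nonlinear.
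\end{theorem}

Both theorems extend to all $n\ge26$ by adjoining uncoupled Burgers equations with distinct speeds.

\subsection{Important consequences of the main theorem}

\subsubsection{Strong traces do not give uniqueness}
A bounded function which is BV in $x$ for each $t$ has the Strong Trace Property, by dominated convergence. Hence weak-BV uniqueness is false for general systems with a strictly convex entropy, and so is every weak-BV stability estimate. This remains so if the competitor is small in $L^\infty$. By \cite{Krupa} the Strong Trace Property cannot be omitted; we find that it is not sufficient, so in general it is not the boundary between uniqueness and non-uniqueness. Lipschitz solutions, on the other hand, are unique in the class of Definition~\ref{def:adm}, by weak-strong uniqueness \cite{Dafermos}. Within this one class, uniqueness therefore depends on the data.

\subsubsection{The smallness assumption of the $L^1$ theory is needed}
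In \cite{BDL}, the hypothesis that the solution stays in the domain of the semigroup cannot be replaced by small data, small oscillation and uniformly bounded total variation.

\subsubsection{Local admissibility criteria do not help}
Near each point with $t>0$, a solution in (b) is either Lipschitz or consists of two smooth pieces separated by a weak Lax shock with a viscous profile. A local criterion which accepts such pieces accepts all of these solutions.

\subsection{Additional remarks}
Here is the mechanism, described informally. Let $\bar U$ be a weak centered rarefaction of an intermediate family. The relative entropy of $U$ with respect to $\bar U$ has the source term
\[
-\partial_x\nabla\eta(\bar U)\cdot\big(F(U)-F(\bar U)-DF(\bar U)(U-\bar U)\big).
\]
In gas dynamics this term is nonpositive. In our system it is positive for waves of one right-moving family, which we call $b$. Such a wave gains little by crossing a weak fan once. We arrange that resonant interactions turn it into a left-moving wave on the right side of the fan, and back into a $b$-wave on the left side. The gain of the trapped wave then pays for a small flux of outgoing waves, which are later dissipated by shocks. The resulting solution is periodic in $\log t$ at fixed $x/t$, and it has Riemann initial data.

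We first construct the solution and then fit $F,\eta,q$ to it. This order is taken from M\"uller and \v Sver\'ak \cite{MS} and from \cite{Krupa}, with an embedded three-dimensional manifold in place of a $T_N$ configuration. Absorbing errors in flat perturbations of the coefficients goes back to the counterexamples of Pli\'s \cite{Plis}. Resonant interactions were described by Majda and Rosales \cite{MR}. Pego \cite{Pego} showed, for their asymptotic equations, that resonance can prevent waves from breaking, and Joly, M\'etivier and Rauch \cite{JMR} used it to produce growth of the total variation at small amplitude. Non-uniqueness through solutions periodic in $\log t$ is one of the scenarios proposed for the Navier--Stokes equations by Jia and \v Sver\'ak \cite{JS}.

\subsection{Open questions}
Our systems are designed for the purpose. In Theorem~\ref{thm:main} the nonlinearity of the family of the rarefaction is bounded below uniformly in $\delta$, but that of the other $25$ families is not. Accordingly, in Theorem~\ref{thm:one} those families are degenerate at the limit state $0$. We do not settle the following.

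\begin{openquestion}
Can Theorem~\ref{thm:one} hold for a system in which each family is genuinely nonlinear or linearly degenerate in a full neighborhood of the limit state? What happens for magnetohydrodynamics, and what is the smallest possible $n$?
\end{openquestion}

\subsection{Outline of the paper}
Section~\ref{sec:phases} constructs the resonant phases. Section~\ref{sec:diag} introduces the reference system and a family of diagonal systems near it. Section~\ref{sec:approx} builds an approximate solution inside the fan, and Section~\ref{sec:ext} makes it an exact solution of a nearby system. Section~\ref{sec:gnl} makes that system genuinely nonlinear. The two theorems are proved in Sections~\ref{sec:main} and~\ref{sec:one}. The only results on conservation laws that we use are Kru\v zkov's theorem and Oleinik's inequality for scalar equations; see \cite{Dafermos}.

\section{The existence of a resonant configuration}\label{sec:phases}

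Let $\T^2=(\R/2\pi\mathbb Z)^2$. A \emph{phase} is a function $k\theta_1-l\theta_2+\text{const}$ on $\T^2$, where $k,l$ are nonzero integers. Its \emph{speed} is $k/l$. The \emph{hexad} generated by two phases $\alpha,\beta$ consists of
\[
\alpha,\quad\beta,\quad\alpha+\beta,\quad\alpha-\beta,\quad\alpha+2\beta,\quad2\alpha+\beta .
\]
Its cosines satisfy
\begin{equation}\label{eq:hexad}
\begin{aligned}
\cos(\alpha+\beta)+\cos(\alpha-\beta)&=2\cos\alpha\cos\beta,\\
\cos\alpha+\cos(\alpha+2\beta)&=2\cos\beta\cos(\alpha+\beta),\\
\cos\beta+\cos(2\alpha+\beta)&=2\cos\alpha\cos(\alpha+\beta).
\end{aligned}
\end{equation}

Let $\vartheta_i$, $i\in\cI_+$, be the twelve phases of the two hexads generated by
\[
(\alpha,\beta)=(3\theta_1-2\theta_2,\ \theta_1-\theta_2)
\quad\text{and}\quad
(\alpha,\beta)=\big(3(\theta_1+1)-5\theta_2,\ (\theta_1+1)-2\theta_2\big).
\]
Their speeds are $\frac32,1,\frac43,2,\frac54,\frac75$ and $\frac35,\frac12,\frac47,\frac23,\frac59,\frac7{12}$. Let $\vartheta_i$, $i\in\cI_-$, be the twelve phases obtained by replacing $\theta_2$ with $-\theta_2$. Finally put $\vartheta_b=3\theta_1-\theta_2$ and
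\[
\cI=\cI_+\cup\cI_-\cup\{b\}.
\]
We write $\vartheta_i=k_i\theta_1-l_i\theta_2+\text{const}$ and $c_i=k_i/l_i$. The $25$ speeds $c_i$ are distinct and nonzero, and $c_b=3$. Let $i_\pm\in\cI_\pm$ be the index with speed $\pm2$, and let $\cI'_\pm=\cI_\pm\setminus\{i_\pm\}$.

\begin{lemma}\label{lem:phases}
For either choice of sign:
\begin{enumerate}
\item[(i)] the map $\theta\mapsto(\cos\vartheta_i)_{i\in\cI_\pm}$ embeds $\T^2$ in $\R^{12}\setminus\{0\}$;
\item[(ii)] there are numbers $A_i>0$, $i\in\cI'_\pm$, such that for every $\theta\in\T^2$ the vectors
\[
\sin\vartheta_i\,\big(1,\ c_i^{-1},\ c_i^{-2},\ A_i\cos\vartheta_i\big),\qquad i\in\cI'_\pm,
\]
span $\R^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat the sign $+$. Call $i$ \emph{bad} at $\theta$ if $\vartheta_i(\theta)\in\frac\pi2\mathbb Z$, and \emph{good} otherwise. Since the speeds are distinct, the set $X$ of points with at least two bad indices is finite. If two indices of the first hexad are bad, then $\theta\in\pi\mathbb Q^2$. Each phase of the second hexad then lies in $k_i+\pi\mathbb Q$, so all of its indices are good. The same holds with the hexads exchanged. Hence $\cI'_+$ contains at least five good indices at every point, and at least ten outside $X$.

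(i) The existence of two good indices shows that the map is an immersion and avoids $0$. The numbers $\cos\alpha$, $\cos\beta$, $\cos(\alpha+\beta)$ determine $(\alpha,\beta)\in\T^2$ up to a common sign. For both hexads the linear part of $\theta\mapsto(\alpha,\beta)$ has determinant $-1$. So if $\theta'\ne\theta$ had the same image as $\theta$, we would have $\theta'=-\theta$ and $\theta'+(1,0)=-\theta-(1,0)$. This gives $2\in2\pi\mathbb Z$, which is false.

(ii) By the Vandermonde determinant, the first three components of the vectors span $\R^3$. If (ii) fails at $\theta$, there is therefore a polynomial $p$ of degree at most two with
\[
A_i=p(1/c_i)/\cos\vartheta_i(\theta)\qquad\text{for all good }i\in\cI'_+ .
\]
For each $\theta\in X$, this confines $A\in\R^{11}$ to a proper linear subspace. For $\theta\notin X$, it expresses ten coordinates of $A$ as smooth functions of the five parameters $(\theta,p)$. So (ii) holds for almost every $A$.
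\end{proof}

We fix such numbers $A_i$. The next lemma will provide genuine nonlinearity.

\begin{lemma}\label{lem:H}
Let $\bar a_i\in C^\infty([0,1])$, $i\in\cI$. Suppose that at each point either $\bar a_i>0$ for all $i\in\cI_+$, or $\bar a_i>0$ for all $i\in\cI_-$. Let
\[
\Sigma_0=\big\{(v,y)\in[0,1]\times\R^{\cI}:\ y=(\bar a_i(v)\cos\vartheta_i(\theta))_{i\in\cI}\text{ for some }\theta\big\}.
\]
For every compact $K\subset\R^{\cI}$ there is a smooth function $H(v,y)$ which vanishes together with its gradient on $\Sigma_0\cup\{y=0\}$, and satisfies $\partial_{y_i}^3H\ge6$ on $[0,1]\times K$ for all $i\in\cI$.
\end{lemma}

\begin{proof}
These properties are preserved by partitions of unity in $v$. We may therefore work on a compact interval on which, say, $\bar a_i>0$ for all $i\in\cI_+$. Put $x_i=y_i/\bar a_i(v)$ for $i\in\cI_+$. The identities \eqref{eq:hexad} give six polynomials $Q_1(x),\dots,Q_6(x)$, affine in each variable, which vanish on $\Sigma_0$ and at $x=0$. For each $i\in\cI_+$, one of them has $\partial_{x_i}Q\equiv1$. For $j\in\cI\setminus\cI_+$, Lemma~\ref{lem:phases}(i) gives a smooth function $h_j(x)$ with $h_j(0)=0$ and $h_j\big((\cos\vartheta_i)_{i\in\cI_+}\big)=\cos\vartheta_j$. Set
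\[
H=C_0\Big(\sum_{i\in\cI_+}y_i\Big)\sum_{m=1}^6Q_m(x)^2+\sum_{j\in\cI\setminus\cI_+}\big(y_j-\bar a_j(v)h_j(x)\big)^3 .
\]
This function vanishes as required, and $\partial_{y_j}^3H=6$ for $j\notin\cI_+$. For $i\in\cI_+$, the first term contributes $6C_0\sum_m(\partial_{y_i}Q_m)^2\ge6C_0/\bar a_i^2$ to $\partial^3_{y_i}H$. The contribution of the second term is bounded for $y\in K$. It remains to take $C_0$ large.
\end{proof}

\section{Entropy variables and diagonal systems}\label{sec:diag}

\subsection{Entropy variables}
We use Godunov's form of the equations \cite{Godunov}. Given a system with a strictly convex entropy, put
\begin{equation}\label{eq:godunov}
V=\nabla\eta(U),\qquad L(V)=V\cdot U-\eta,\qquad M(V)=V\cdot F-q .
\end{equation}
Then $U=\nabla L(V)$ and $F=\nabla M(V)$. Conversely, any two smooth \emph{potentials} $L,M$ on a ball, with $D^2L>0$, define through these formulas a system with a strictly convex entropy. Its speeds and eigenvectors, in the variable $V$, solve $(D^2M-\lambda D^2L)\rho=0$. Differentiate this relation along $\rho$ and multiply by $\rho$. For a simple eigenvalue we obtain
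\begin{equation}\label{eq:Gamma}
D^2L[\rho,\rho]\;\nabla\lambda\cdot\rho=(D^3M-\lambda D^3L)[\rho,\rho,\rho]=:\Gamma .
\end{equation}
So a family is genuinely nonlinear where $\Gamma\neq0$.

\subsection{Diagonal systems}
We index the coordinates of $\R^{26}$ by $\{0\}\cup\cI$ and write $e_j$ for the standard basis. The following systems have Riemann invariants $r_0=w$ and $r=(r_i)_{i\in\cI}$; they are rich in the sense of Serre \cite{Serre}. Let $\sigma$ and $\kappa$ be functions close to $0$ in $C^\infty([-1,1])$, with $\kappa(0)=0$. Define
\[
\hat c_i(s)=\frac{c_i}{1-c_i\kappa(s)},\qquad
\lambda_0=w+\sigma(w),\qquad\lambda_i=w+\hat c_i(r_i),
\]
\[
P_i(w,s)=\exp\Big(-\int_0^w\frac{dw'}{\hat c_i(s)-\sigma(w')}\Big).
\]
For $i\in\cI$ put
\begin{align*}
U_i&=\int_0^{r_i}P_i(w,s)\,ds,&F_i&=\int_0^{r_i}(w+\hat c_i(s))P_i(w,s)\,ds,\\
\eta_i&=\int_0^{r_i}sP_i(w,s)\,ds,&q_i&=\int_0^{r_i}s\,(w+\hat c_i(s))P_i(w,s)\,ds,
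\end{align*}
and then
\begin{equation}\label{eq:U0}
\begin{aligned}
U_0&=w-\eta_b,&F_0&=\int_0^w\lambda_0(w')\,dw'-q_b,\\
\eta&=\frac{w^2}2+\sum_{i\in\cI}\eta_i,\qquad&q&=\int_0^ww'\lambda_0(w')\,dw'+\sum_{i\in\cI}q_i .
\end{aligned}
\end{equation}
The term $-\eta_b$ in $U_0$ is what makes the fan amplify $b$-waves.

Write $\bU=(U,\eta)$ and $\bF=(F,q)$, with values in $\R^{27}$. Since $\partial_w[(w+\hat c_i)P_i]=\lambda_0\,\partial_wP_i$, we have
\begin{equation}\label{eq:diag}
\partial_{r_j}\bF=\lambda_j\,\partial_{r_j}\bU,\qquad j\in\{0\}\cup\cI .
\end{equation}
For $\sigma=\kappa=0$ we have $U=(w,r)$ up to quadratic terms, and $\eta=\frac12|U|^2$ up to cubic terms. So near the origin $(F,\eta,q)$ are functions of $U$. By \eqref{eq:diag} they form a strictly hyperbolic system with speeds $\lambda_j$ and a strictly convex entropy. The \emph{reference system} $(F^*,\eta^*,q^*)$ is the one with $\sigma=\kappa=0$. We denote its potentials by $L^*,M^*$.

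Solving the equations $V\cdot\partial_{r_j}U=\partial_{r_j}\eta$ gives
\begin{equation}\label{eq:V}
V_0=w+O(|r|^2),\qquad V_b=(1+V_0)\,r_b,\qquad V_i=r_i\quad(i\in\cI_+\cup\cI_-),
\end{equation}
uniformly in $\sigma,\kappa$. On the \emph{axis} $r=0$ we have $U=V=we_0$, and the eigenvector $\partial_{r_j}V$ is a positive multiple of $e_j$.

Fix a closed ball $\cW\subset\{|V|\le\frac15\}$ centered at $0$, near which $L^*,M^*$ are defined and $D^2L^*>0$. Fix a smaller concentric open ball $\cV$ with $\overline\cV\subset\nabla L^*(\operatorname{int}\cW)$. Any smooth potentials close to $(L^*,M^*)$ in $C^2(\cW)$ define a strictly hyperbolic system with a strictly convex entropy on $\overline\cV$. If the potentials converge to $(L^*,M^*)$ in $C^\infty(\cW)$, then the systems converge to the reference system in $C^\infty(\overline\cV)$. The potentials of the diagonal systems converge in this way when $\sigma,\kappa\to0$ in $C^\infty$.

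\section{An approximate solution inside the fan}\label{sec:approx}

Fix an interval $I=[w_-,w_+]$ with $0<w_-<w_+$ and $w_+e_0\in\cV$; in particular $w_+<\frac15$. The fan is the region $x/t\in I$. The construction has one small parameter $\eps$. Constants $c,C>0$ may depend on $I$ but not on $\eps$.

\subsection{Choice of amplitudes}
Given $\sigma$ and amplitudes $a_i(w)$, write
\[
p_i(w)=P_i(w,0),\qquad\nu_i=c_ip_i\,(a_i^2)'+\sigma p_i'a_i^2 .
\]
Note that $p_i'=-p_i/(c_i-\sigma)$ and $p_i(0)=1$, so $p_i$ does not depend on $\kappa$. The identities \eqref{eq:balance} below are the averaged conservation laws for $U_0$ and $\eta$.

\begin{lemma}\label{lem:amp}
There are a compact interval $I_0\subset(w_-,w_+)$, a point $w_0\in I_0$, a number $\gamma>0$, and functions $\sigma$ and $a_i\ge0$ \textup{(}$i\in\cI$\textup{)}, smooth in $(w,\eps)\in[-1,1]\times[0,\eps_0]$, such that:
\begin{enumerate}
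\item[(i)] $\sigma$ and all $a_i'$ vanish outside $I_0$, and $a_i(w_\pm)=0$ unless $i\in\cI_\pm$;
\item[(ii)] where $\pm(w-w_0)\ge0$, we have $a_{i_\pm}>0$ and $a_i=\gamma A_i$ for all $i\in\cI'_\pm$;
\item[(iii)] for all $w$,
\begin{equation}\label{eq:balance}
\sigma=\frac{\eps^2}4\,\nu_b,\qquad w\,\nu_b+\sum_{i\in\cI}\nu_i=0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose disjoint compact intervals $I_1,I_2\subset(w_-,w_+)$, with $I_1$ on the left. Let $w_0$ lie strictly between them and let $I_0$ be their convex hull. Let $\phi_1$ be smooth and nondecreasing, equal to $0$ to the left of $I_1$ and to $1$ to its right. Let $\phi_2$ be smooth and nonincreasing, equal to $1$ to the left of $I_2$ and to $0$ to its right. Put
\[
a_b=\phi_1\phi_2,\qquad a_i=\gamma A_i\phi_1\quad(i\in\cI'_+),\qquad a_i=\gamma A_i\phi_2\quad(i\in\cI'_-).
\]
Substitute $p_b'=-p_b/(3-\sigma)$ in the first identity of \eqref{eq:balance}. For small $\eps$, the implicit function theorem gives $\sigma$ as a smooth function of $(w,p_b,\eps)$ which vanishes when $\eps\,(a_b^2)'=0$. We then solve the differential equation for $p_b$. This determines $\sigma$, supported in $I_1\cup I_2$, and hence all $p_i$.

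For the two remaining amplitudes set
\[
(a_{i_-},a_{i_+})=
\begin{cases}
\big(\sqrt{z_-},\ \gamma\phi_1\big),&w\le w_0,\\
\big(\sqrt{z_-(w_0)}\,\phi_2,\ \sqrt{z_+}\big),&w\ge w_0 .
\end{cases}
\]
The second identity of \eqref{eq:balance} is a linear differential equation for $z_-$ on $w\le w_0$, and for $z_+$ on $w\ge w_0$. We solve these with $z_-(w_-)=z_+(w_0)=\gamma^2$. The solutions are locally constant outside $I_1\cup I_2$, so the two definitions match smoothly. It remains to show that $z_\pm>0$. By continuity it suffices to do so for $\eps=0$.

For $\eps=0$ the equation reads $\sum_iJ_i\,(a_i^2)'=0$, where
\[
J_b=3(1+w)e^{-w/3},\qquad J_i=c_ie^{-w/c_i}\quad(i\ne b).
\]
The ratio
\[
g(w)=\frac{J_b}{|J_{i_-}|}=\frac32(1+w)e^{-5w/6}
\]
is positive and strictly increasing on $[0,\frac15]$. On $I_1$ we find $z_-'=(\phi_1^2)'\,(g+O(\gamma^2))$. So for small $\gamma$,
\[
\gamma^2\le z_-\le\max_{I_1}g+O(\gamma^2).
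\]
On $I_2$ we find
\[
J_{i_+}z_+'=-(\phi_2^2)'\,|J_{i_-}|\,\big(g-z_-(w_0)+O(\gamma^2)\big).
\]
Since $\min_{I_2}g>\max_{I_1}g$, the right side is nonnegative if $\gamma$ is small. Thus $z_+\ge\gamma^2$.
\end{proof}

By (i), all waves present on the two edges of the fan are outgoing.

\subsection{Choice of the diagonal system}
Let $B\ge1$ be an upper bound for all $a_i$. Set
\[
\omega=e^{1/\eps},\qquad\mu=1/\omega .
\]
Let $\chi$ be a smooth even function with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $\kappa$ be the odd function with
\begin{equation}\label{eq:kappa}
\kappa'(s)=\mu+\sqrt\eps\,\Big(1-\chi\Big(\frac s{B\eps}\Big)\Big)e^{-|s|^{-1/2}} .
\end{equation}
Because $e^{-|s|^{-1/2}}$ is flat at $0$, we have $\kappa\to0$ in $C^\infty$ as $\eps\to0$. For small $\eps$,
\begin{equation}\label{eq:kappa2}
\kappa'\ge\mu,\qquad\kappa(s)=\mu s\ \text{ for }|s|\le B\eps,\qquad\kappa'(s)\ge\sqrt\mu\ \text{ for }|s|\ge2B\eps .
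\end{equation}
From now on, \emph{the diagonal system} is the one defined by this $\kappa$ and by the function $\sigma$ of Lemma~\ref{lem:amp}. Its potentials $L,M$ converge to $L^*,M^*$ in $C^\infty(\cW)$.

We call a family of smooth functions $\Phi_\eps$ \emph{negligible} if for each $k$ there is $m$ such that $\|\Phi_\eps\|_{C^k}\le\mu\eps^{-m}$ for small $\eps$. Negligible families tend to $0$ in $C^\infty$. They stay negligible when variables are rescaled by powers of $\eps$, and when multiplied by functions whose $C^k$ norms are bounded by powers of $1/\eps$.

\subsection{The profile}
A \emph{profile} is a function of $(\xi,\theta)\in I\times\T^2$. For each $\theta^0\in\T^2$, it defines a function in the fan through
\begin{equation}\label{eq:subst}
\xi=\frac xt,\qquad\theta=\theta^0+\omega\Big(\log t,\frac xt\Big).
\end{equation}
Write $\partial_1,\partial_2$ for the derivatives in $\theta$, and $\mathcal D=\partial_\xi+\omega\partial_2$. Then $t\partial_x$ acts on profiles as $\mathcal D$, and $t\partial_t$ acts as $\omega\partial_1-\xi\mathcal D$. With $\bG=\bF-\xi\bU$, the profile of $t(\bU_t+\bF_x)$ is therefore
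\begin{equation}\label{eq:R}
\bR=(1+\omega\partial_1)\bU+\mathcal D\bG .
\end{equation}

Let $f(s,\vartheta)$, $|s|\le\frac12$, be the smooth solution of $f_s=ff_\vartheta$ with $f(0,\vartheta)=\cos\vartheta$. We have $|f|\le1$, and the $\vartheta$-means of $f$ and $f^2$ are $0$ and $\frac12$ for all $s$. Our approximate solution is
\begin{equation}\label{eq:profile}
w=\xi,\qquad r_i=\eps a_i(\xi)f_i,\qquad f_i=f\Big(\eps k_i\int_{w_-}^\xi a_i,\ \vartheta_i(\theta)\Big).
\end{equation}
It satisfies $|r_i|\le B\eps$ and
\begin{equation}\label{eq:dr}
\partial_2r_i=-c_i^{-1}\partial_1r_i,\qquad\partial_\xi r_i=r_i\,\partial_1r_i+\eps a_i'f_i .
\end{equation}
Let $\bU,\bF,\bG,V$ now denote the quantities of the diagonal system evaluated on \eqref{eq:profile}.

\begin{lemma}\label{lem:residual}
The residual $\bR$ is supported in $I_0\times\T^2$ and is bounded in every $C^k$ norm as $\eps\to0$. Its mean over $\theta_1$ is negligible.
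\end{lemma}

\begin{proof}
By \eqref{eq:diag},
\[
\bR=\sum_j\big[\omega\partial_1r_j+(\lambda_j-\xi)\mathcal Dr_j\big]\,\partial_{r_j}\bU .
\]
For $j=0$ the bracket equals $\sigma$. For $i\in\cI$, \eqref{eq:kappa2} gives $\omega/\hat c_i(r_i)=\omega/c_i-r_i$. By \eqref{eq:dr}, the bracket then equals $\hat c_i(r_i)(\partial_\xi r_i-r_i\partial_1r_i)=\eps\hat c_i(r_i)a_i'f_i$. Thus
\[
\bR=\sigma\,\partial_w\bU+\eps\sum_{i\in\cI}\hat c_i(r_i)\,a_i'f_i\,\partial_{r_i}\bU ,
\]
which proves the first assertion. Replacing $\hat c_i(s)$ by $c_i$ and $P_i(w,s)$ by $p_i(w)$ changes this expression by a negligible amount. After that replacement its components are
\[
R_i=\eps(\sigma p_i'a_i+c_ip_ia_i')f_i,\qquad
R_0=\sigma-\frac{\eps^2}2\nu_bf_b^2,\qquad
R_\eta=\sigma\xi+\frac{\eps^2}2\sum_{i\in\cI}\nu_if_i^2 .
\]
Since $k_i\ne0$, the $\theta_1$-means of $f_i$ and $f_i^2$ are $0$ and $\frac12$. By \eqref{eq:balance}, all components have mean zero.
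\end{proof}

\section{Extension to $F$, $\eta$, and $q$}\label{sec:ext}

We correct the densities and fluxes so that all $27$ conservation laws hold exactly. Then we look for entropy variables compatible with them. In this order both steps are linear.

\subsection{An exact profile}

\begin{proposition}\label{prop:exact}
There are profiles $\tilde\bU=(\tilde U,\tilde\eta)$, $\tilde\bF=(\tilde F,\tilde q)$ and $\tilde V$, which differ from $\bU,\bF,V$ by negligible functions supported in $I_0\times\T^2$, with the following properties. Under \eqref{eq:subst}, $\tilde\bU_t+\tilde\bF_x=0$ for every $\theta^0$. Moreover, as $1$-forms on $I\times\T^2$,
\begin{equation}\label{eq:forms}
d\tilde\eta=\tilde V\cdot d\tilde U,\qquad d\tilde q=\tilde V\cdot d\tilde F .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the conservation laws.} Let $\mathbf E=(1+\omega\partial_1)^{-1}\bR$. The Fourier multiplier of this operator is $1$ on the zero mode in $\theta_1$, and has modulus at most $\mu$ on the other modes. By Lemma~\ref{lem:residual} and Sobolev embedding, $\mathbf E$ is negligible and supported in $I_0\times\T^2$. Put
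\[
\tilde\bU=\bU-\mathbf E,\qquad\tilde\bF=\bG+\xi\tilde\bU .
\]
By \eqref{eq:R},
\begin{equation}\label{eq:exact}
(1+\omega\partial_1)\tilde\bU+\mathcal D\bG=0 .
\end{equation}
This is the profile form of $\tilde\bU_t+\tilde\bF_x=0$.

\emph{Step 2: reduction to five linear equations.} Consider the vectors
\[
\tilde\bT_1=\partial_\xi\tilde\bU,\quad\tilde\bT_2=\partial_1\tilde\bU,\quad\tilde\bT_3=\partial_2\tilde\bU,\quad\tilde\bT_4=\partial_1\bG,\quad\tilde\bT_5=\partial_\xi\bG+\tilde\bU .
\]
We have $d\tilde\bF=d\bG+\tilde\bU\,d\xi+\xi\,d\tilde\bU$, and \eqref{eq:exact} gives $\partial_2\bG=-\tilde\bT_2-\mu\tilde\bT_5$. So \eqref{eq:forms} holds as soon as
\begin{equation}\label{eq:five}
(\tilde V,-1)\cdot\tilde\bT_m=0,\qquad m=1,\dots,5 .
\end{equation}
Let $\bT_m$ be the same vectors with $\bU$ in place of $\tilde\bU$. By \eqref{eq:diag},
\[
d\bG+\bU\,d\xi=\sum_j(\lambda_j-\xi)\,\partial_{r_j}\bU\,dr_j .
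\]
Hence each $\bT_m$ is a combination of the vectors $\partial_{r_j}\bU$, and $(V,-1)\cdot\bT_m=0$.

\emph{Step 3: the five equations are independent.} Let $T$ be the $5\times26$ matrix whose rows are the $\bT_m$ without their last entries. We claim that its smallest singular value is at least $c\eps^2$. Expand the rows in the basis $\partial_{r_j}U$, which is uniformly nondegenerate. The five coefficients of $\partial_wU$ are $(1,0,0,0,\sigma)$. Suppose $\pm(\xi-w_0)\ge0$ and $i\in\cI'_\pm$. Then $a_i=\gamma A_i$ and $a_i'=0$, so by \eqref{eq:dr} the five coefficients of $\partial_{r_i}U$ are
\[
\partial_1r_i\,\big(r_i,\ 1,\ -c_i^{-1},\ \hat c_i(r_i),\ \hat c_i(r_i)\,r_i\big).
\]
Divide the five rows by $1,\eps,\eps,\eps,\eps^2$ and let $\eps\to0$. The quotient $\sigma/\eps^2$ converges by \eqref{eq:balance}. The coefficient vectors therefore converge uniformly to $(1,0,0,0,*)$ and
\[
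-\gamma A_ik_ic_i\sin\vartheta_i\,\big(0,\ c_i^{-1},\ -c_i^{-2},\ 1,\ \gamma A_i\cos\vartheta_i\big),\qquad i\in\cI'_\pm .
\]
These span $\R^5$ by Lemma~\ref{lem:phases}(ii). The claim follows by compactness.

\emph{Step 4: solution.} The matrix $\tilde T$ formed from the $\tilde\bT_m$ differs from $T$ by a negligible amount, so it obeys the same bound. The vector $h\in\R^5$ with entries
\[
h_m=(V,-1)\cdot\tilde\bT_m=(V,-1)\cdot(\tilde\bT_m-\bT_m)
\]
is negligible and supported in $I_0\times\T^2$. All derivatives of $(\tilde T\tilde T^{\mathsf T})^{-1}$ are bounded by powers of $1/\eps$. So
\[
\tilde V=V-\tilde T^{\mathsf T}(\tilde T\tilde T^{\mathsf T})^{-1}h
\]
solves \eqref{eq:five} and has the stated properties.
\end{proof}

\subsection{An extension operator}
In the space of entropy variables we use the stretched coordinates
\[
Y=(v,y),\qquad v=V_0,\qquad y_i=V_i/\eps\quad(i\in\cI).
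\]
Let $Y_\eps\colon I\times\T^2\to\R^{26}$ be the map $\tilde V$ in these coordinates, and let $\Sigma_\eps$ be its image. By \eqref{eq:V}, $Y_\eps$ converges in $C^\infty$ to
\[
Y_0(\xi,\theta)=\big(\xi,\ (\bar a_i(\xi)\cos\vartheta_i(\theta))_{i\in\cI}\big),
\]
where $\bar a_b=(1+\xi)a_b$ and $\bar a_i=a_i|_{\eps=0}$ for $i\ne b$. By Lemmas~\ref{lem:phases}(i) and~\ref{lem:amp}(ii), $Y_0$ is an embedding. Its image lies in $\{0<|y|_\infty<2B\}$.

Choose compact intervals $I_0\subset I'\subset I''\subset I$, each in the interior of the next. For small $\eps$, the implicit function theorem shows that the slices $\Sigma_\eps\cap\{v=\text{const}\}$, $v\in I''$, form a smooth family of embedded tori, converging smoothly to those of $Y_0$. Nearest-point projection within each slice gives a map $\Pi_\eps$, from a tube of fixed radius around these tori to $I\times\T^2$. It satisfies $\Pi_\eps\circ Y_\eps=\mathrm{id}$, the map $Y_\eps\circ\Pi_\eps$ preserves $v$, and all derivatives of $\Pi_\eps$ are bounded uniformly in $\eps$. Let $\psi$ be a fixed cutoff on the slab $\{v\in I''\}$, equal to $1$ near the tori, and supported in the intersection of the tube with $\{0<|y|_\infty<3B\}$.

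Let $g$ be a scalar profile and $h$ a vector profile with $dg=h\cdot dY_\eps$. On the slab define
\begin{equation}\label{eq:ext}
\mathcal E(g,h)(Y)=\psi(Y)\Big[g(\Pi_\eps Y)+h(\Pi_\eps Y)\cdot\big(Y-Y_\eps(\Pi_\eps Y)\big)\Big].
\end{equation}
On $\Sigma_\eps$ its value is $g$, and its differential is $(dg-h\cdot dY_\eps)\circ d\Pi_\eps+h\cdot dY=h\cdot dY$. The operator $\mathcal E$ is bounded in every $C^k$ norm, uniformly in $\eps$. If $g$ and $h$ are supported in $I_0\times\T^2$, then $\mathcal E(g,h)$ vanishes for $v\notin I'$, and we extend it by zero.

\subsection{The new potentials}

\begin{proposition}\label{prop:pot}
There are negligible functions $L_1(V)$ and $M_1(V)$, compactly supported in $\{v\in I',\ 0<|y|_\infty<3B\}$, such that on $I\times\T^2$
\[
\nabla(L+L_1)(\tilde V)=\tilde U,\qquad\nabla(M+M_1)(\tilde V)=\tilde F .
\]
\end{proposition}

\begin{proof}
Put $g=\tilde V\cdot\tilde U-\tilde\eta-L(\tilde V)$ and $h=\tilde U-\nabla L(\tilde V)$. By \eqref{eq:godunov}, both expressions vanish when the tildes are removed. So they are negligible and supported in $I_0\times\T^2$. By \eqref{eq:forms}, $dg=h\cdot d\tilde V$. Write this $1$-form in the coordinates $Y$, and let $L_1$ be the extension \eqref{eq:ext}. For $M_1$, use $g=\tilde V\cdot\tilde F-\tilde q-M(\tilde V)$ and $h=\tilde F-\nabla M(\tilde V)$.
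\end{proof}

\section{Genuine nonlinearity}\label{sec:gnl}

The diagonal system is genuinely nonlinear, because $\partial_w\lambda_0=1+\sigma'$ and $\partial_{r_i}\lambda_i=\hat c_i(r_i)^2\kappa'(r_i)$. Near $\Sigma_\eps$, however, the margin is only of order $\mu$, and $L_1,M_1$ may exceed it. We restore genuine nonlinearity by a further perturbation which does not affect the solution.

\begin{proposition}\label{prop:gnl}
There is a negligible function $N(V)$, supported in $\{v\in I'',\ |y|_\infty\le6B\}$, whose gradient vanishes on $\Sigma_\eps$ and on the axis, such that for small $\eps$ every family of the system with potentials
\begin{equation}\label{eq:final}
L+L_1,\qquad M+M_1+N
\end{equation}
is genuinely nonlinear on $\cW$.
\end{proposition}

\begin{proof}
\emph{Step 1: definition of $N$.} Apply Lemma~\ref{lem:H} to the functions $\bar a_i$ and to $K=\{|y|_\infty\le6B\}$. The profiles $H\circ Y_\eps$ and $\nabla H\circ Y_\eps$ tend to $0$ in $C^\infty$. Hence
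\[
H_\eps=H-\mathcal E(H\circ Y_\eps,\nabla H\circ Y_\eps)
\]
is bounded in $C^\infty(I''\times K)$, and satisfies $\partial_{y_i}^3H_\eps\ge1$ there for small $\eps$. It vanishes together with its gradient on $\Sigma_\eps$ and on $\{y=0\}$.

Fix an integer $m\ge0$ with $\|(L_1,M_1)\|_{C^3(\cW)}\le\mu\eps^{-m}$ for small $\eps$. Let $0\le\zeta\le1$ be a cutoff equal to $1$ on $I'$ and supported in the interior of $I''$. Put
\[
\Lambda=\mu\eps^{-m-1},\qquad\ell=3(m+2),\qquad Z=\zeta(v)\prod_{j\in\cI}\chi\Big(\frac{y_j}{3B}\Big),\qquad N=\Lambda\eps^3Z^\ell H_\eps .
\]
Then $N$ is negligible, and has the stated support and vanishing properties. Each derivative in $V$ costs at most a factor $1/\eps$, and $Z=1$ on the supports of $L_1$ and $M_1$. So, pointwise,
\begin{equation}\label{eq:Nbounds}
|D^3N|\le C\Lambda Z^{\ell-3},\qquad
|D^2N|+\sum_{k=2,3}\big(|D^kL_1|+|D^kM_1|\big)\le C\eps\Lambda Z^{\ell-3}.
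\end{equation}

\emph{Step 2: the coefficients \eqref{eq:Gamma}.} Let $\rho_j$ be the unit eigenvectors of the diagonal system, oriented like $\partial_{r_j}V$, and let $\Gamma_j$ be the corresponding coefficients. Then $\Gamma_0\ge c$ and $\Gamma_i\ge c\,\kappa'(r_i)$. Let $\rho_j^\sharp,\Gamma_j^\sharp$ be the same objects for \eqref{eq:final}. Each difference $\Gamma_j^\sharp-\Gamma_j$ is $O(\Lambda)$ and vanishes outside the support of $Z$. In particular $\Gamma_0^\sharp>0$.

Fix $i\in\cI$ and a point in the support of $Z$. If $|y_i|\ge3B$, then $|r_i|\ge2B\eps$ by \eqref{eq:V}. By \eqref{eq:kappa2}, $\Gamma_i^\sharp\ge c\sqrt\mu-C\Lambda>0$.

Suppose $|y_i|<3B$. Near the point, $Z$ does not depend on $y_i$, so $\partial_{V_i}^3N\ge\Lambda Z^\ell$. The point is within $C\eps$ of the axis, so $\rho_i^\sharp=e_i+O(\eps)$. Simple eigenvalues and their unit eigenvectors depend smoothly on the two Hessians. Therefore \eqref{eq:Gamma} and \eqref{eq:Nbounds} give
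\[
\Gamma_i^\sharp\ \ge\ \Gamma_i+D^3N[\rho_i^\sharp,\rho_i^\sharp,\rho_i^\sharp]-C\eps\Lambda Z^{\ell-3}
\ \ge\ c\mu+\Lambda\big(Z^\ell-C\eps Z^{\ell-3}\big).
\]
The last bracket is negative only if $Z^3<C\eps$, and then it is at least $-(C\eps)^{\ell/3}=-(C\eps)^{m+2}$. Thus $\Gamma_i^\sharp\ge c\mu-C^{m+2}\eps\mu$, which is positive for small $\eps$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We take the system with potentials \eqref{eq:final}. As $\eps\to0$ it converges to the reference system in $C^\infty(\overline\cV)$. For small $\eps$ it is strictly hyperbolic, has a strictly convex entropy, and is genuinely nonlinear in every family. By \eqref{eq:V}, it coincides with the diagonal system near the hypersurfaces $\{w=w_\pm\}$.

\subsection{Riemann data}
Fix a small $d\ge0$, independent of $\eps$. In Riemann invariants, let
\begin{align*}
U_L&:\quad w=w_-,\quad r_i=d\ \text{ for }i\in\cI_-,\quad r_i=0\ \text{ otherwise},\\
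U_R&:\quad w=w_+,\quad r_i=-d\ \text{ for }i\in\cI_+,\quad r_i=0\ \text{ otherwise}.
\end{align*}
We take $d=0$ for (a) and $d>0$ for (b). The system does not depend on $d$.

The gradients of $L_1$, $M_1$ and $N$ vanish on the axis. So the new flux still satisfies $F(we_0)=\big(\int_0^w\lambda_0\big)e_0$, where $\lambda_0=w+\sigma(w)$ is increasing. For $d=0$ the states $U_L=w_-e_0$ and $U_R=w_+e_0$ are therefore joined by a centered rarefaction wave. It belongs to the $13$th family in order of speed.

\subsection{The solution inside the fan}
Fix $\theta^0\in\T^2$. For $x/t\in I$, let $U(x,t)$ be the profile $\tilde U$ evaluated at \eqref{eq:subst}. Propositions~\ref{prop:pot} and~\ref{prop:gnl} give $F(\tilde U)=\tilde F$. So $U$ is a smooth solution in the fan, by Proposition~\ref{prop:exact}. Near the two edges it is given by \eqref{eq:profile}. On the edge $x=w_\pm t$ we have $w=w_\pm$, and $r_j=0$ for $j\in\cI\setminus\cI_\pm$.

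\subsection{The solution outside the fan}
For $z:=x-w_+t>0$ we set $w=w_+$ and $r_j=0$ for $j\in\cI\setminus\cI_+$. Since $r_b=0$, these states lie in the affine subspace
\begin{equation}\label{eq:affine}
U_0=w_+,\qquad U_j=0\quad(j\in\cI\setminus\cI_+).
\end{equation}
On it $F_0$ and these $F_j$ are constant, while for $i\in\cI_+$ both $U_i$ and $F_i$ depend only on $r_i$. The system thus reduces, also for weak solutions, to twelve uncoupled scalar conservation laws. In the coordinates $(z,t)$ the $i$th law has speed $\hat c_i(r_i)$, and its flux is strictly convex.

Fix $i\in\cI_+$. Let $g(t)$ be the trace of $r_i$ from the fan on $z=0$, and put $\bar c(t)=\hat c_i(g(t))$. Both functions are $2\pi/\omega$-periodic in $\log t$. We have $|g|\le B\eps$ and $|tg'|\le C\eps\omega$, so \eqref{eq:kappa2} gives
\[
|\bar c-c_i|\le C\mu,\qquad|t\,\bar c\,'(t)|\le C\eps .
\]
Consider the characteristics $z=\bar c(s)(t-s)$, $s>0$. For a large constant $C_1$ and small $\eps$,
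\[
\partial_s\big[\bar c(s)(t-s)\big]\le-\bar c(s)+C\eps\,(1+t/s)\le-c_i/2\qquad\text{whenever }s\ge C_1\eps t .
\]
Assigning the value $g(s)$ to these parts of the characteristics therefore defines a smooth solution $r^\sharp$ of the scalar law in a region
\[
\Omega=\{t\ge0,\ z<(c_i-C_2\eps)\,t\},\qquad C_2\ge1 .
\]
It has trace $g$ on $z=0$, satisfies $|r^\sharp|\le B\eps$, and is invariant under the dilation of $(z,t)$ by $e^{2\pi/\omega}$.

\smallskip
\emph{Case $d=0$.} Let $r_i$ be given by the Kru\v zkov solution on the whole line with data $r^\sharp(z,0)$ for $z<0$ and $0$ for $z>0$. It satisfies $|r_i|\le B\eps$, so all its speeds are within $C\mu$ of $c_i$. By finite speed of propagation, $r_i=r^\sharp$ in $\Omega$, and $r_i=0$ for $z>(c_i+C\mu)t$. Oleinik's inequality $\partial_z\hat c_i(r_i)\le1/t$ bounds the variation of $\hat c_i(r_i)$ on $0\le z\le3t$ independently of $t$. Since $\hat c_i'\ge c\mu$, the variation of $r_i(\cdot,t)$ on $z\ge0$ is also bounded independently of $t$. We use the restriction of $r_i$ to $z\ge0$.

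\smallskip
\emph{Case $d>0$.} The speed of a jump from a state $|r|\le B\eps$ to the state $-d$ is
\[
S(r)=\frac{\int_{-d}^r\hat c_i(s)P_i(w_+,s)\,ds}{\int_{-d}^rP_i(w_+,s)\,ds}.
\]
By \eqref{eq:kappa}, $c_i-\hat c_i$ is bounded below by a positive multiple of $\sqrt\eps$ on $[-d,-d/2]$. Also $\hat c_i\le c_i+C\mu$ on $[-d,B\eps]$. So there is $c_d>0$ such that, for small $\eps$, the function $S$ takes values in
\[
J=\big[c_i-C\sqrt\eps,\ c_i-c_d\sqrt\eps\,\big]\subset(0,\ c_i-C_2\eps).
\]
For $X=z/t$, the Rankine--Hugoniot equation $\dot z=S(r^\sharp(z,t))$ becomes
\[
t\dot X=S\big(r^\sharp(Xt,t)\big)-X .
\]
This equation is smooth, periodic in $\log t$, and leaves $J$ forward invariant. Its period map has a fixed point in $J$. We obtain a smooth curve $z=tX(t)$, $0<t<\infty$, with $X$ periodic in $\log t$. Put $r_i=r^\sharp$ for $0\le z<tX(t)$, and $r_i=-d$ for $z>tX(t)$. This is a piecewise smooth entropy solution with one shock. Its variation is periodic in $\log t$ and bounded.

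\smallskip
The region $x<w_-t$ is treated in the same way, using the families $\cI_-$. Because $\kappa$ is odd, the substitution $z=w_-t-x$, $r_i\to-r_i$ turns the scalar laws there into laws of the above form, with different positive weights $P_i$.

\subsection{Admissibility}
The function $U$ is now defined for all $t>0$. It is locally Lipschitz near the closed fan, so it is a weak solution, and it conserves every entropy there. It equals the Riemann data for $|x|>3t$, so it attains them in $L^1_{\rm loc}$. In the fan it is smooth in $(x/t,\log t)$ and periodic in $\log t$. With the bounds outside the fan, this gives $\sup_t\TV(U(\cdot,t))<\infty$, and hence continuity in time.

Outside the fan, $r_i$ can be discontinuous only where $x/t=w_\pm+c_i+O(\sqrt\eps)$. These sectors are disjoint. So each jump involves one component $U_i$, and is an entropy shock of a strictly convex scalar law. The corresponding Hugoniot curve of the system is the line in the direction $e_i$, and the other speeds stay away from the shock speed. The Lax inequalities, the Liu condition, and the existence of a profile for the viscosity $U_{xx}$ thus follow from their scalar versions.

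Let $\bar\eta$ be any convex entropy of the system. Its restriction to \eqref{eq:affine} is an entropy of the uncoupled system. So $(\lambda_i-\lambda_j)\,\partial_{U_i}\partial_{U_j}\bar\eta=0$ there, for $i,j\in\cI_+$. On the box of states that we use, $\bar\eta$ is therefore a sum of convex functions of the single variables $U_i$. Its flux is the sum of the corresponding scalar fluxes. Thus \eqref{eq:entropy} holds for $\bar\eta$ to the right of the fan, and likewise to the left. We conclude that $U$ is an admissible BV solution. For $d>0$ it has the structure described in (b).

\subsection{Conclusion}
By Lemma~\ref{lem:phases}(i), the map $\theta\mapsto\tilde U(w_+,\theta)$ is injective for small $\eps$. Different choices of $\theta^0\in\T^2$ thus give different values at the point of continuity $(x,t)=(w_+,1)$, and so different solutions. None of them is self-similar, since none is constant along the ray $x=w_+t$.

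All values of these solutions lie within $C(d+\eps)$ of the segment $Ie_0$. Given $\delta$ and $k$, we first choose $w_+$ small, then $d$, and finally $\eps$. This proves Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:one}}\label{sec:one}

Choose points $w_je_0\in\cV$, $j\ge1$, with $w_j\downarrow0$. Choose cutoffs $\varphi_j\in C_c^\infty(\operatorname{int}\cW)$ with disjoint supports, such that $\varphi_j=1$ on an open ball $\mathcal B_j$ centered at $w_je_0$. The gradient of the first potential in \eqref{eq:final} fixes the axis and is uniformly bi-Lipschitz. So there is a ball $\cV_j\subset\cV$, centered at $w_je_0$ and of radius at most $1/j$, whose states have entropy variables in $\mathcal B_j$ for each system of Section~\ref{sec:main} with small $\eps$.

Apply the construction with a short interval $I\ni w_j$ and a small $d>0$. For small $\eps$, the solutions in (a) and (b), the rarefaction wave, and the boxes of states used outside the fan all lie in $\cV_j$. Let $L^{(j)},M^{(j)}$ be the potentials \eqref{eq:final}. They converge to $L^*,M^*$ in $C^\infty(\cW)$ as $\eps\to0$. Given $\delta_0>0$, we can therefore choose $\eps=\eps_j$ so that also
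\[
\big\|\varphi_j\,(L^{(j)}-L^*,\ M^{(j)}-M^*)\big\|_{C^{j+2}(\cW)}\le2^{-j}\delta_0 .
\]
The potentials
\[
L^*+\sum_j\varphi_j\,(L^{(j)}-L^*),\qquad M^*+\sum_j\varphi_j\,(M^{(j)}-M^*)
\]
are then smooth. If $\delta_0$ is small, they define a strictly hyperbolic system with a strictly convex entropy on $\overline\cV$. On $\cV_j$ this system coincides with the $j$th one. In particular it is genuinely nonlinear there, and the solutions constructed for the $j$th system solve it. The proof of their admissibility used only states in $\cV_j$, so it applies unchanged. Since the balls $\cV_j$ shrink to the origin, (a) and (b) hold for every $\delta>0$. \qed

\end{document}
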